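# One-dimensional symmetry of minimizers for phase-transition energies of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of Savin's theorem for $(-\Delta)^ku=u-u^3$, for every $k\ge2$, and for $\Delta^2u-\beta\Delta u=u-u^3$, for every $\beta\ge0$: all entire minimizers in dimension $n\le7$ are one-dimensional. We first show that the optimal one-dimensional profile is unique and nondegenerate. We then prove an excess-decay theorem that uses no maximum principle, Modica inequality or monotonicity formula, and that also applies to systems. As consequences, diffuse interfaces converge in $C^1$ near regular points of the limiting minimal surface, and the De Giorgi-type conjecture of Bonheure and Hamel holds for $n\le 8$ under Savin's limit assumption.

## 1. Introduction

### Setting

Let $k\ge1$, $\alpha_1,\dots,\alpha_{k-1}\ge0$ and $\alpha_k=1$. Let $W\in C^\infty(\mathbb R^m)$ be nonnegative, with exactly two zeros $a^\pm$, and with $D^2W(a^\pm)>0$. Using the Euclidean norm on tensors, put
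$$e(u)=\frac12\sum_{j=1}^k\alpha_j|D^ju|^2+W(u),\qquad E(u;\Omega)=\int_\Omega e(u).$$
A *minimizer* in $\Omega\subset\mathbb R^n$ is a function $u\in H^k_{\rm loc}$ of locally finite energy whose energy cannot be decreased by adding any $\varphi\in C_c^\infty(\Omega)$. It solves
$$Au+\nabla W(u)=0,\qquad A=\sum_j\alpha_j(-\Delta)^j .$$

The **model cases** are $m=1$ and $W(u)=\frac14(1-u^2)^2$, with one of the following operators:

* **(P)** $A=(-\Delta)^k$, $k\ge3$;
* **(F)** $A=\Delta^2-\beta\Delta$, $\beta\ge0$ (the extended Fisher–Kolmogorov equation).

Write $J$ for the energy on $\mathbb R$. Let $X=q_0+H^k(\mathbb R;\mathbb R^m)$, where $q_0$ is smooth and equals $a^\pm$ near $\pm\infty$. The optimal-profile problem is $\sigma=\inf_XJ$. Consider the following property.

> **(H)** The infimum $\sigma$ is attained exactly at the translates of one function $q$, and the $L^2$-kernel of $A+D^2W(q)$ on $\mathbb R$ is spanned by $q'$.

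### Previous results

The rescaled energies $\Gamma$-converge to a multiple of the perimeter. This is due to Modica and Mortola [MM] for $k=1$, to Fonseca and Mantegazza [FM] for $k=2$, and to Brusca, Donati and Solci [BDS] for all $k$. The paper [BDS] uses the operator norm of $D^ku$, which gives the same profile problem. General norms and intermediate derivatives are treated in [BDT], and fractional orders in [BP]. These theorems give $L^1$ convergence of minimizers. They do not show that minimizers actually follow the optimal profile across the interface, which is the picture described in the introduction of [BDS].

For $k=m=1$ that picture is a theorem. Caffarelli and Córdoba [CC] proved density estimates. Savin [Sa] proved that entire minimizers are one-dimensional for $n\le7$; see also Wang [Wa]. This fails for $n\ge8$ [LWW]. The recent preprints on stable solutions [C+, L+, O] and on anisotropic energies [CLL] also concern scalar second-order equations.

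For $k\ge2$ much less is known.

* In case (F) with $\beta\ge\sqrt8$, the equation factors and has a comparison principle. The profile is then unique [vdB]. Bonheure and Hamel [BH] proved one-dimensional symmetry of solutions with $\|u\|_\infty<\sqrt5$ that tend to $\pm1$ *uniformly* as $x_n\to\pm\infty$. They conjectured the analogue of De Giorgi's conjecture.
* For $0\le\beta<\sqrt8$, minimizing profiles exist [PTV], but they oscillate, and there are infinitely many other heteroclinics (see [BH, §2]). Smyrnelis [Sm] describes uniqueness of the minimizing one as "a very difficult open problem".
* I know of no uniqueness or symmetry result in case (P).

For second-order systems, Fusco [Fu] classified minimizers in $\mathbb R^2$ under a half-plane condition.

### New results

**Theorem A.** *Property (H) holds in every model case. Up to translation, $q$ is odd and has exactly one zero, which is simple.*

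For a set $F$, write $u_F=a^+1_F+a^-1_{F^c}$. From now on $n\ge2$.

**Theorem B.** *Assume (H), and let $u$ be a nonconstant bounded minimizer in $\mathbb R^n$. If $n\le7$, then*
$$u(x)=q(x\cdot\nu-h)\qquad\text{for some }\nu\in S^{n-1},\ h\in\mathbb R .$$
*The same holds in any dimension if $u(R_i\,\cdot)\to u_F$ in $L^1_{\rm loc}$ for some $R_i\to\infty$ and some half-space $F$. In the model cases, boundedness is automatic when $n<4k$.*

Thus **in every model case with $n\le7$, every entire minimizer is $\pm1$ or a planar copy of $q$**, with no further hypothesis. To my knowledge Theorem B is also new for second-order systems. Uniqueness cannot be dropped from (H), even when $n=2$ [ABG, Sm].

**Theorem C.** *Assume (H). Let $\varepsilon_i\to0$, and let $v_i$ be uniformly bounded minimizers in $\Omega$ of*
$$\int\frac12\sum_j\alpha_j\varepsilon_i^{2j-1}|D^jv|^2+\frac1{\varepsilon_i}W(v).$$
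*Along a subsequence, $v_i\to u_F$ locally uniformly off $\partial F$, where $F$ minimizes perimeter in every ball compactly contained in $\Omega$.*

*Let $x_0$ be a regular point of $\partial F$, with inner normal $\nu$. If $x_i\to x_0$ and $v_i(x_i)$ stays away from $a^\pm$, then every subsequential limit of $v_i(x_i+\varepsilon_ix)$ has the form $q(x\cdot\nu-h)$. In the model cases, the sets $\{v_i=0\}$ are eventually graphs near $x_0$, and they converge to $\partial F$ in $C^1$.*

**Corollary D.** *Let $\beta\ge\sqrt8$ and $n\le8$. Let $u$ solve $\Delta^2u-\beta\Delta u=u-u^3$ in $\mathbb R^n$, with $\partial_nu>0$ and $u\to\pm1$ pointwise as $x_n\to\pm\infty$. Then $u$ is one-dimensional.*

This is Conjecture 1.2 of [BH] under the limit assumption used in [Sa]. We do not prove that the dimension bounds are sharp for $k\ge2$, and we verify (H) only for the quartic potential.

### Method

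Theorem A uses a Birman–Schwinger estimate to show that *every* critical point below an explicit energy level is a nondegenerate local minimum. Any two minimizers can be joined below that level, so they agree up to translation. The sine integral serves as a test function for all $k\geq 3$ at once.

Theorem B follows De Giorgi's excess-decay scheme. As in [Fu, Sm], we view $u$ as a map into the space of profiles. Related diffuse excess-decay arguments for second-order problems appear in [Wa, DHP]. We use standard elliptic estimates and the classical theory of perimeter minimizers [Gi], including the theorem that a nontrivial perimeter minimizer in $\mathbb R^n$, $n\le7$, is a half-space.

## 2. One-dimensional preliminaries

Fix any $\rho\in(0,1)$ so small that the closed balls of radius $2\rho$ about $a^\pm$ are disjoint and $D^2W>0$ on them. We say that $u$ is *near* $a^\pm$ where $|u-a^\pm|<\rho$. Let $\Gamma(u)$ be the set where $u$ is near neither well.

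On bounded sets, $W$ is comparable to the squared distance from $\{a^\pm\}$. For functions with a given $C^1$ bound, every unit ball centred on $\Gamma(u)$ carries a definite amount of energy. We freely use the interpolation inequality $\|v\|_{H^k}\le C(\|v\|_2+\|D^kv\|_2)$. It holds with a uniform constant on half-lines, on balls of radius at least $1$, and on infinite cylinders over such balls.

**Lemma 1.** *Let $v_i$ be functions on intervals, bounded in $C^1$ and with bounded energy. Suppose $v_i$ is near $a^-$ on an interval $I_i^-$ and near $a^+$ on an interval $I_i^+$ to its right, with $|I_i^\pm|\to\infty$. Then, after translations, a subsequence converges locally uniformly and weakly in $H^k_{\rm loc}(\mathbb R)$ to some $v\in X$. In particular, the lower limit of the energies is at least $\sigma$.*

*Proof.* The set $\Gamma(v_i)$ is covered by boundedly many unit intervals. Along a subsequence, its part between $I_i^-$ and $I_i^+$ splits into a fixed number of groups of bounded diameter, whose mutual distances diverge. Between consecutive groups, $v_i$ is near a single well. So some group has $a^-$ on its left and $a^+$ on its right.

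Centre at that group and pass to the limit. The limit has finite energy and is within $\rho$ of $a^\pm$ near $\pm\infty$. By interpolation it belongs to $X$. ∎

In this section and the next, a *solution* means a bounded finite-energy solution on $\mathbb R$. A solution tends to wells at $\pm\infty$. Since the wells are hyperbolic equilibria, it does so exponentially, with all derivatives. Stationarity under dilations gives
$$\int W(v)=\frac12\sum_j(2j-1)\alpha_j\int|v^{(j)}|^2.\tag{1}$$

Call a solution $v\in X$ *strictly stable* if $A+D^2W(v)\ge0$, with kernel $\mathbb Rv'$. The essential spectrum is positive, so the second variation is then $H^k$-coercive on the $H^k$-orthogonal complement of $v'$. Let $\mathcal O_v$ be the set of translates of $v$. For $z$ sufficiently $H^k$-close to $\mathcal O_v$, Taylor expansion at the nearest point gives
$$J(z)-J(v)\asymp\operatorname{dist}(z,\mathcal O_v)^2,\qquad \|J'(z)\|\ge c\operatorname{dist}(z,\mathcal O_v).\tag{2}$$

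Under (H), put $\zeta=\sum_j(-1)^{j-1}j\alpha_jq^{(2j-1)}$. By (1),
$$\int q'\cdot\zeta=\sum_jj\alpha_j\int|q^{(j)}|^2=\sigma.\tag{3}$$

**Lemma 2.** *Assume (H) and fix $K$. There are $\delta_0,C>0$ and a smooth function $h$ on an $H^k$-neighbourhood of $\mathcal O_q$ with the following properties. If $v\in X$, $\|v\|_{C^1}\le K$ and $J(v)\le\sigma+\delta_0$, then $h(v)$ is defined, and $\varphi=v(\cdot+h(v))-q$ satisfies*
$$\int\varphi\cdot\zeta=0,\qquad\|\varphi\|_{H^k}^2\le C(J(v)-\sigma),\qquad\|\varphi\|_\infty\le\rho/2 .$$
*If two such functions satisfy $\|v-\tilde v\|_\infty\le\delta_0$, then $|h(v)-h(\tilde v)|\le C\|v-\tilde v\|_\infty$.*

*Proof.* Let $v_i$ be a $C^1$-bounded minimizing sequence. By Lemma 1 and (H), we may assume $v_i\rightharpoonup q$ locally. Apply lower semicontinuity on $(-T,T)$ and on its complement. Since $J(v_i)\to J(q)$, the energies converge on each of these sets.

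So $v_i\to q$ strongly in $H^k(-T,T)$, and the energy outside is small when $T$ is large. The latter forces $v_i$ to be near $a^\pm$ for $\pm t>T$, where the energy controls $\|v_i-a^\pm\|_{H^k}^2$. Hence $v_i-q\to0$ in $H^k(\mathbb R)$.

For small $\delta_0$, therefore, $v$ is close to $\mathcal O_q$ and (2) applies. By (3), the function $s\mapsto\int(v(\cdot+s)-q)\cdot\zeta$ has derivative at least $\sigma/2$ wherever $\|v(\cdot+s)-q\|_\infty$ is small. The implicit function theorem gives $h$ and the bounds on $\varphi$.

Finally, if $v$ and $\tilde v$ are uniformly close, so are the corresponding translates of $q$, and hence $|h(v)-h(\tilde v)|$ is small. The derivative bound then gives $|h(v)-h(\tilde v)|\le\frac2\sigma\|\zeta\|_1\|v-\tilde v\|_\infty$. ∎

## 3. Proof of Theorem A

In the model cases, the energy controls $\|v\|_{L^4}+\|v^{(k)}\|_{L^2}$ on unit intervals, and hence controls $\|v\|_{C^1}$. By Lemma 1, $\sigma$ is attained.

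Let $G$ be the convolution kernel of $(A+2)^{-1}$ on $\mathbb R$. Put
$$P(v)=\int(1-v^2)^2,\qquad P_*=\frac{2}{9\|G\|_2^2}.$$

### 3.1 A spectral threshold

**Lemma 3.** *Every nonconstant solution satisfies $P(v)\ge P_*/2$. A solution $v\in X$ with $P(v)<P_*$ is strictly stable.*

*Proof.* Let $\psi=1-v^2$. The linearized operator is
$$A+2-3\psi=(A+2)^{1/2}(I-T)(A+2)^{1/2},\qquad T=(A+2)^{-1/2}\,3\psi\,(A+2)^{-1/2}.$$
The operator $T$ is self-adjoint. By Cauchy–Schwarz and Plancherel,
$$\|T\|_{HS}^2=\frac9{4\pi^2}\iint\hat G(\xi)\hat G(\eta)|\hat\psi(\xi-\eta)|^2\,d\xi\,d\eta\le9\|G\|_2^2\|\psi\|_2^2=\frac{2P(v)}{P_*}.$$
It has the eigenvalue $1$, with eigenfunction $(A+2)^{1/2}v'$. This proves the first claim. If $\|T\|_{HS}^2<2$, that eigenvalue is simple and all others have modulus less than $1$. This proves the second. ∎

In case (P), the substitution $\xi^{2k}=2x$ gives, for $j=0,1,2$,
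$$\|G^{(j)}\|_2^2=\frac1\pi\int_0^\infty\frac{\xi^{2j}\,d\xi}{(\xi^{2k}+2)^2}=\frac{\kappa\big(\frac{2j+1}{2k}\big)}{4\pi(2j+1)},\qquad\kappa(s)=2^s(1-s)\frac{\pi s}{\sin\pi s}.\tag{4}$$
The function $\kappa$ is log-convex, being $2^s$ times the product of the Gamma function at $1+s$ and at $2-s$. Moreover,
$$\kappa(0)=1,\qquad\kappa(\tfrac16)<1,\qquad\kappa(\tfrac12)<1.111,\qquad\kappa(\tfrac56)<1.555.\tag{5}$$
In particular, $P_*\ge8\pi/9$.

### 3.2 Solutions of low energy

Set $\tau=1.95/32$ in case (P), and $\tau=P_*/32$ in case (F).

**Lemma 4.** *Let $v\in X$ and $\tilde v$ be solutions with $J(v)+J(\tilde v)\le\sigma+\tau$. Then $P(v)+P(\tilde v)<P_*$. Consequently $\tilde v$ is constant and $v$ is strictly stable. In case (P), every minimizer of $J$ on $X$ has $P(v)\le8/\pi$.*

*Proof.* The consequence follows from Lemma 3, so we prove the inequalities.

*Case (P).* By (1), solutions satisfy $P=(4-2/k)J$. Consider
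$$S(t)=\frac2\pi\int_0^t\frac{\sin s}s\,ds .$$
We have $S-\operatorname{sgn}=O(1/|t|)$ and $\widehat{S'}=2\cdot1_{[-1,1]}$. So $S\in X$ and $\int|S^{(k)}|^2=\frac4{\pi(2k-1)}$.

The function $\psi=1-S^2$ is in $L^2$ and is entire of exponential type $2$. By Paley–Wiener, $\int\psi(t)\frac{\sin2t}{\pi t}\,dt=\psi(0)=1$. Two integrations by parts give
$$P(S)=\int4tSS'\psi=\frac8\pi\int S\psi\sin t=\frac8\pi\int(3\psi-2)\frac{\sin2t}{\pi t}=\frac8\pi .$$
Hence $(4-2/k)\sigma\le(4-2/k)J(S)=8/\pi$, and
$$P(v)+P(\tilde v)\le\frac8\pi+4\tau<2.791<\frac{8\pi}9\le P_* .$$

*Case (F).* By (1), solutions satisfy $J=\frac13P+\frac\beta3\int v'^2$. For $v\in X$ we have $\frac{16}9=\big(\int(1-v^2)v'\big)^2\le P(v)\int v'^2$. Therefore
$$J(v)+J(\tilde v)\ge\Phi\big(P(v)+P(\tilde v)\big),\qquad\Phi(p)=\frac p3+\frac{16\beta}{27p}.$$
Differentiating $\int_{\mathbb R}(\xi^4+\beta\xi^2+c)^{-1}d\xi=\pi c^{-1/2}(\beta+2\sqrt c)^{-1/2}$ at $c=2$ gives
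$$P_*=\frac{16}9\sqrt{2\varsigma},\qquad\varsigma=\frac{(\beta+2\sqrt2)^3}{(\beta+3\sqrt2)^2}.$$
Both $\varsigma$ and $\beta/\varsigma$ increase with $\beta$. Also $\varsigma(0)>5/4$, $\varsigma(1)>2$ and $\beta/\varsigma<1$. In particular $\Phi$ increases on $[P_*,\infty)$, so it suffices to show $\Phi(P_*)>\sigma+\tau$.

We have $\sigma\le J(\tanh\lambda t)=\frac8{15}\lambda^3+\frac23\beta\lambda+\frac1{3\lambda}$. The choice $\lambda=(2\varsigma)^{-1/2}$ gives
$$\frac{\Phi(P_*)-\sigma-\tau}{P_*}\ge\frac{11}{96}-\frac{3\beta}{32\varsigma}-\frac3{40\varsigma^2}.$$
For $\beta\le1$, the right side is at least $\frac{11}{96}-\frac3{64}-\frac6{125}>0$. For $\beta\ge1$, it is at least $\frac{11}{96}-\frac3{32}-\frac3{160}>0$. ∎

### 3.3 The shape of a minimizer

**Lemma 5.** *Every minimizer $v$ of $J$ on $X$ has exactly one zero, which in case (P) is simple. Moreover,*
$$N(v):=\int(1-|v|)_+^4\le32\tau .$$

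*Proof. Case (F).* We use a known reflection argument (cf. [PTV]). At a zero of $v$, the odd reflection of either half of $v$ belongs to $X$. So each half has energy at least $\sigma/2$. Two zeros would leave no energy between them, which is impossible. Also $N(v)\le P(v)<P_*=32\tau$.

*Case (P).* Put $\psi=1-v^2$, $M=\|v\|_\infty\ge1$ and $M_j=\|v^{(j)}\|_\infty$.

*Derivative bounds.* Since $v'=G*(3\psi v')$, we have $M_{j+1}\le3\|G^{(j)}\|_2(8/\pi)^{1/2}M_1$. By (4), (5) and log-convexity,
$$M_2\le0.822\,M_1,\qquad M_3\le0.754\,M_1 .$$
Taylor's formula gives $M_1\le M/l+l^2M_3/6$ for every $l>0$. Taking $l=1.63$, we obtain
$$M_1\le\tfrac{12}{13}M,\qquad M_2\le0.76\,M,\qquad M_3\le0.696\,M.\tag{6}$$

*The cost of overshooting.* If $M>1$, then $|v|$ attains $M$ at some $t_0$, and $|v(t)|\ge M-\frac12M_2(t-t_0)^2$. Since $\psi^2\ge4(|v|-1)^2$ where $|v|\geq1$,
$$\int_{\{|v|>1\}}\psi^2\ge\frac{64}{15}(M-1)^2\sqrt{\frac{2(M-1)}{M_2}}\ge b(M):=6.9\,\frac{(M-1)^{5/2}}{M^{1/2}}.\tag{7}$$
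This also holds when $M=1$. The function $b$ is increasing and convex.

*Zeros.* Since $v$ goes from $-1$ to $1$, either it has a single simple zero, or it has at least three zeros counted with multiplicity. Suppose the latter.

Let $0<s<1$ and $r=s/M$. Suppose a component $(t_-,t_+)$ of $\{|v|<s\}$ contains zeros $t_1,\dots,t_j$, counted with multiplicity. The Hermite remainder formula gives $|v(t)|\le\frac{M_j}{j!}\prod_l|t-t_l|$. Multiplying these inequalities at $t_-$ and $t_+$, and using AM–GM, gives
$$t_+-t_-\ge2\,(j!\,s/M_j)^{1/j}.$$
Three zeros are distributed among components as $1+1+1$, $1+2$ or $3$. So (6) gives
$$|\{|v|<s\}|\ge\min\Big\{6.5\,r,\ \tfrac{13}6r+3.24\,r^{1/2},\ 4.1\,r^{1/3}\Big\}\ge6.5\,r-2.75\,r^3 .$$
The last step is again AM–GM:
$$3.24\,r^{1/2}+2.75\,r^3\ge5(0.81^4\cdot2.75)^{1/5}r\ge5r,$$
$$4.1\,r^{1/3}+2.75\,r^3\ge4\big((4.1/3)^3\cdot2.75\big)^{1/4}r\ge6.5\,r .$$
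Integrate against $4s(1-s^2)\,ds$ over $(0,1)$ and add (7). This yields
$$P(v)\ge\Xi(M):=\frac{52}{15M}-\frac{22}{35M^3}+b(M).$$
We claim that $\Xi>2.55$ on $[1,\infty)$.

* On $[1,1.1]$, the first two terms together exceed $2.6$.
* On $[1.1,1.8]$, $\Xi$ is convex, with $\Xi(1.2)>2.637$ and $-0.14<\Xi'(1.2)<0$. The tangent line at $1.2$ gives the claim.
* On $[1.8,\infty)$, $b>2.9$.

This contradicts $P(v)\le8/\pi<2.55$. So $v$ has a single simple zero.

*The bound on $N$.* Where $|v|\le1$ we have $\psi^2-(1-|v|)^4=4|v|(1-|v|)^2$. The function $v$ crosses $(-1,1)$ with speed at most $M_1$. Hence
$$P(v)-N(v)\ge\frac2{3M_1}+b(M)\ge\frac{13}{18M}+b(M)\ge0.6 .$$
For the last inequality, treat the ranges $[1,1.2]$, $[1.2,1.45]$ and $[1.45,\infty)$ separately, using $b(1.2)>0.11$ and $b(1.45)>0.7$. Thus $N(v)\le1.95$. ∎

### 3.4 Uniqueness

Let $v_1,v_2$ be minimizers, translated so that both vanish at $0$. By Lemma 5, $v_1v_2\ge0$. Put $w=v_2-v_1$.

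**The segment between them has low energy.** The function $s\mapsto J(v_1+sw)-\sigma$ is a quartic polynomial with double zeros at $0$ and $1$. Therefore
$$J(v_1+sw)=\sigma+\tfrac14s^2(1-s)^2\int w^4.\tag{8}$$
Subtracting the two equations gives $Aw=(1-w^2-3v_1v_2)w$. Since $A\ge0$,
$$\int w^4\le\int w^4+2\langle Aw,w\rangle=\int w^2(2-w^2-6v_1v_2).$$
Put $x=\min(|v_1|,|v_2|)$ and $z=|w|$. We claim that the last integrand satisfies
$$z^2(2-z^2-6x^2-6xz)\le(1-x)_+^4 .$$
This is clear for $x\ge1$. For $x<1$, the right side minus the left side equals
$$\big((1-x)^2-z^2\big)^2-xz^2(4-8x-6z).$$
We may assume $4-8x-6z>0$. Then $x<\frac12$ and $z\le\frac23(1-x)$, so the first term is at least $\frac{75}{243}(1-x)^4$. Maximizing over $z$, the subtracted term is at most $\frac{64}{243}x(1-2x)^3\le\frac{64}{243}(1-x)^4$. This proves the claim.

Hence $\int w^4\le N(v_1)+N(v_2)\le64\tau$. By (8), the segment from $v_1$ to $v_2$ lies in $\{J\le\sigma+\tau\}$.

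**Compactness.** Suppose $z_i\in X$, $J(z_i)\le\sigma+\tau$ and $J'(z_i)\to0$. By Lemma 1, after translations a subsequence converges locally to a solution $v\in X$.

The sets $\Gamma(z_i)$ stay in a fixed interval $[-T,T]$. Otherwise, recentring at escaping points would give a nonconstant solution $\tilde v$ with $J(v)+J(\tilde v)\le\sigma+\tau$, contradicting Lemma 4. Uniform convexity of $W$ near the wells now gives
$$c\|z_i-v\|_{H^k}^2\le J'(z_i)[z_i-v]+C\|z_i-v\|_{L^2(-T,T)}^2 .$$
So $z_i-v\to0$ in $H^k$. By Lemma 4, $v$ is strictly stable.

**Conclusion.** Consider the $H^k$-gradient flow of $J$. It exists for all positive times, because $J$ is smooth and $\int\|\dot z\|^2\le J(z(0))$.

By (2), the orbit of a strictly stable solution attracts a neighbourhood of itself, and this neighbourhood contains no other critical orbit. So the basins of attraction of these orbits are open and pairwise disjoint. Along every trajectory there are times at which $J'\to0$. By the compactness just proved, the basins cover $\{J\le\sigma+\tau\}$.

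The segment is connected, so it lies in one basin. Its endpoints are stationary, so they are translates of each other. Together with Lemma 4, this proves (H).

Normalize $q(0)=0$. Uniqueness gives $q(t)=-q(-t)$. In case (F), evaluating the first integral $q'q'''-\frac12q''^2-\frac\beta2q'^2+W(q)=0$ at $0$ shows $q'(0)\ne0$. This completes the proof of Theorem A. ∎

## 4. Density estimates and the sharp-interface limit

From now on we assume (H) and consider minimizers with $|u|\le K$. Constants may depend on $n,\alpha_j,W,K,\rho$.

By elliptic regularity, all derivatives of $u$ are uniformly bounded at distance at least $1$ from the boundary. For either well $a$ we have $|\nabla W(u)|\le C|u-a|$, and therefore
$$\|u-a\|_{H^k(B_1(x))}\le C\|u-a\|_{L^2(B_2(x))}.\tag{9}$$
Fix a smooth $\chi:\mathbb R^m\to[0,1]$ that equals $0$ on $B_\rho(a^-)$ and $1$ on $B_\rho(a^+)$. Then
$$|\nabla\chi(u)|\le C1_{\Gamma(u)}\le CW(u).\tag{10}$$

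**Lemma 6.** *Let $u$ be a minimizer in $B_{R+1}(x)$, with $R\ge1$.*

1. *$E(u;B_R(x))\le CR^{n-1}$.*
2. *If $u$ is near a well $a$ throughout $B_R(x)$, then $|D^j(u-a)(x)|\le Ce^{-cR}$ for $0\le j\le k$.*
3. *If $x\in\Gamma(u)$, then $E(u;B_R(x))\ge cR^{n-1}$.*

*Proof.* Take $x=0$. Cutting $u$ off to a well $a$ across a shell of unit width gives
$$E(u;B_{s+1})\le C\|u-a\|^2_{H^k(B_{s+1}\setminus B_s)}\qquad(s\geq1).$$
This proves part 1. Averaging over $s\in(R/2,3R/4)$ and using (9) gives, for $R\ge12$,
$$E(u;B_{R/2})\le\frac CR\int_{B_R}|u-a|^2.\tag{11}$$

For part 2, put $I(z)=\int_{B_{L/2}(z)}|u-a|^2$. If $u$ is near $a$ on $B_{2L}(z)$, then (11) and a covering argument give $I(z)\le\frac CL\sup_{B_L(z)}I$. Fix $L\geq 12$ with $C/L\le\frac12$ and iterate, to get $I(0)\le Ce^{-cR}$. Interpolation with the derivative bounds gives part 2.

For part 3, write $E=E(u;B_R)$. By (10), the coarea formula and the relative isoperimetric inequality, one of the sets $\{\chi(u)=0\}$ and $\{\chi(u)=1\}$ has measure at most $CE^{n/(n-1)}$ in $B_R$. So for one of the wells,
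$$\int_{B_R}|u-a|^2\le C\big(E+E^{n/(n-1)}\big).$$
By (11), the ratio $\vartheta(R)=R^{1-n}E(u;B_R)$ satisfies
$$\vartheta(R/2)\le C\big(R^{-1}+\vartheta(R)^{1/(n-1)}\big)\vartheta(R).$$
If $\vartheta(R)$ is small enough, it therefore does not increase under repeated halving, down to a fixed radius $R_0$. But $\vartheta\ge c$ on $[1,2R_0]$, because $0\in\Gamma(u)$. ∎

For a set of finite perimeter, $\partial F$ denotes the support of $|D1_F|$.

**Lemma 7.** *Let $R_i\to\infty$, and let $u_i$ be minimizers in $R_i\Omega$. Along a subsequence, $u_i(R_i\cdot)\to u_F$ in $L^1_{\rm loc}(\Omega)$ and locally uniformly off $\partial F$. The set $F$ minimizes perimeter in every ball compactly contained in $\Omega$. The measures $\mu_i(V)=R_i^{1-n}E(u_i;R_iV)$ converge weakly to $\sigma|D1_F|$.*

*Proof.* By Lemma 6(1) and (10), $\chi(u_i(R_i\cdot))$ is locally bounded in $BV$, and $W(u_i(R_i\cdot))\to0$ in $L^1_{\rm loc}$. So we may assume $u_i(R_i\cdot)\to u_F$ and $\mu_i\rightharpoonup\mu$.

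*Lower bound.* For any direction $\nu$, the density $e(u_i)$ dominates the one-dimensional density along $\nu$. Apply Lemma 1 at each jump of $1_F$ on almost every line parallel to $\nu$. Fatou's lemma and slicing give $\mu\ge\sigma|\partial_\nu1_F|$. Taking the supremum of these measures gives $\mu\ge\sigma|D1_F|$.

*Upper bound.* Let $B_r\Subset B_s\Subset\Omega$ be concentric balls. Let $F'$ be a smooth set, with signed distance $d'$ positive inside. Let $\tilde q$ be a smooth truncation of $q$ that is constant near $\pm\infty$, and put $z_i=\tilde q(R_id'(x/R_i))$. The rescaled energy measures of $z_i$ converge to $J(\tilde q)|D1_{F'}|$.

Join $z_i$ inside to $u_i$ outside across one of the roughly $(s-r)R_i$ unit shells in $R_i(B_s\setminus B_r)$. On that shell, the density is at most
$$C\Big(e(z_i)+\sum_{j=0}^k|D^j(u_i-z_i)|^2\Big).$$
The integrals of $e(z_i)$ and of the terms with $j\ge1$ over $R_iB_s$ are $o(R_i^n)$, by the energy bounds and the Gagliardo–Nirenberg inequality. Choose the best shell, use minimality, and let $J(\tilde q)\to\sigma$. This gives
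$$\mu(B_r)\le\sigma|D1_{F'}|(\overline{B_s})+\frac C{s-r}\big|(F\triangle F')\cap(B_s\setminus B_r)\big| .$$
By approximation, this holds for every $F'$ of finite perimeter. Take $F'\triangle F\Subset B_r$ and let $s\downarrow r$. For almost every $r$ we get $\mu(B_r)\le\sigma|D1_{F'}|(B_r)$. So $F$ is minimizing and $\mu=\sigma|D1_F|$.

Finally, by Lemma 6(3), limit points of $R_i^{-1}\Gamma(u_i)$ in $\Omega$ lie in $\partial F$. Lemma 6(2) then gives the uniform convergence. ∎

## 5. Excess decay

Put $d=n-1$. Let $B_r'$ denote the ball of radius $r$ in $\mathbb R^d$, and let $\omega_d=|B_1'|$. Given a unit vector $\nu$, write $x=y+t\nu$ with $y\perp\nu$, and define
$$\mathcal C(R,\nu)=\{|y|<R,\ |t|<R\},\qquad\mathcal E(R,\nu)=R^{-d}E(u;\mathcal C(R,\nu))-\sigma\omega_d .$$
Call $u$ *flat at $(R,\nu)$* if it is a minimizer in $B_{3R}$, $0\in\Gamma(u)$, and $u$ is near $a^\pm$ on $B_{2R}\cap\{\pm t\ge R/8\}$.

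If $u$ is flat and $R$ is large, we can cut each slice off to the wells at $|t|=R/2$. Lemma 6(2) then gives
$$J\big(u(y,\cdot);(-R,R)\big)\ge\sigma-Ce^{-cR}\qquad(|y|<R).\tag{12}$$

**Proposition 8.** *There are $\theta,\epsilon_0\in(0,1)$ and $C_0$ with the following property. Suppose $u$ is flat at $(R,\nu)$ and*
$$\max\{\mathcal E(R,\nu),R^{-n}\}\le\epsilon^2\le\epsilon_0^2 .$$
*Then there is $\nu'$ with $|\nu'-\nu|\le C_0\epsilon$ such that $u$ is flat at $(\theta R,\nu')$ and $\mathcal E(\theta R,\nu')\le\theta\epsilon^2$.*

*Proof.* Fix $\theta\le1/40$. Consider any sequence of triples $(u,R,\epsilon)$ satisfying the hypotheses with $\nu=e_n$ and $\epsilon\to0$. We omit the index and pass to subsequences freely.

We will find $\nu'$ as required, with $\mathcal E(\theta R,\nu')\le C_1\theta^2\epsilon^2$ eventually. The constants $C_0$ and $C_1$ will not depend on $\theta$ or on the sequence. Choosing $\theta\le1/C_1$ then proves the proposition by contradiction.

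Put $\mathsf S=\epsilon^2R^d$. We have $R\to\infty$ and $\mathsf S\ge1/R$. So errors of size $R^Ce^{-c\sqrt R}$ are $o(\mathsf S)$.

**Step 1: height bound and truncation.** The limit set $F$ of Lemma 7 satisfies
$$|D1_F|(\mathcal C(1,e_n))\le\omega_d=\partial_t1_F(\mathcal C(1,e_n)).$$
So in this cylinder $1_F$ is a nondecreasing function of $t$ alone. Since $0\in\partial F$, we have $F=\{t>0\}$ there.

Hence there are numbers $\delta\to0$, with $\delta R\ge\sqrt R$, such that $u$ is near $a^\pm$ on $\{|y|\le3R/4,\ \delta R\le\pm t\le R\}$. In particular, $u$ is eventually flat at $(\theta R,\nu')$ whenever $\nu'\to e_n$.

Define $U$ on $B'_{R/2}\times\mathbb R$ by cutting $u$ off to the wells, so that $U=u$ for $|t|\le2\delta R$ and $U=a^\pm$ for $\pm t\ge3\delta R$. By Lemma 6(2), $U-u=O(e^{-c\sqrt R})$ in $C^k$ for $|t|<R$.

For a function $Z$ whose vertical slices lie in $X$, define its *slice excess* $\mathsf e_Z(y)=\int e(Z)(y,t)\,dt-\sigma$. It is a sum of nonnegative terms:
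$$\mathsf e_Z(y)=\big[J(Z(y,\cdot))-\sigma\big]+\frac12\sum_j\alpha_j\int\big(|D^jZ|^2-|\partial_t^jZ|^2\big)\,dt.\tag{13}$$
By (12) and the hypothesis,
$$\int_{B'_{R/2}}\mathsf e_U\le2\mathsf S.\tag{14}$$

Suppose $Z=U$ for $|y|\ge R/5$, and that $Z-a^\pm$ and its derivatives up to order $k$ are $O(e^{-c|t|})$ for $\pm t\ge R/4$. Compare $u$ with $u+\eta(t/R)(Z-U)$, where $\eta\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. This gives
$$\int(\mathsf e_U-\mathsf e_Z)\,dy\le o(\mathsf S).\tag{15}$$

**Step 2: a Lipschitz height function.** On $\{\mathsf e_U<\delta_0\}$, Lemma 2 defines a smooth function $h(y)=h(U(y,\cdot))$. The integral $\int U(y,t)\cdot\zeta(t-h(y))\,dt$ is constant there. Differentiate it, integrate by parts in $t$, and use (3):
$$\big(\sigma+O(\sqrt{\mathsf e_U})\big)\nabla h=-\sum_jj\alpha_j\int\nabla_y\partial_t^{j-1}U\cdot q^{(j)}(t-h)\,dt .$$
We have $|D^jU|^2-|\partial_t^jU|^2\ge j|\nabla_y\partial_t^{j-1}U|^2$. By Cauchy–Schwarz, (3) and (13), the right side therefore has norm at most $\sqrt{2\sigma\mathsf e_U}$. Decreasing $\delta_0$ if necessary, we get
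$$\frac\sigma2|\nabla h|^2\le(1+C\sqrt{\mathsf e_U})\,\mathsf e_U.\tag{16}$$

Let $\mathcal G$ be the set of points of $B'_{R/4}$ where the Hardy–Littlewood maximal function of $\mathsf e_U1_{B'_{R/2}}$ is at most $\delta_0/2$. Then $h$ is defined on $\mathcal G$. By (14), $|B'_{R/4}\setminus\mathcal G|\le C\mathsf S$.

We claim that $h$ is $C$-Lipschitz on $\mathcal G$. For pairs of points closer than a small constant, this follows from $|\nabla U|\le C$ and the last part of Lemma 2. For the other pairs, use the rough height
$$\bar h(y)=\int\big(1_{\{t>0\}}-\chi(U(y,t))\big)\,dt .$$
It satisfies $|\bar h|\le3\delta R$, and $|\nabla\bar h|\le C(1+\mathsf e_U)$ by (10). So the maximal function of $|\nabla\bar h|1_{B'_{R/2}}$ is bounded on $\mathcal G$, and hence $\bar h$ is $C$-Lipschitz on $\mathcal G$. Lemma 2 gives $|h-\bar h|\le C$ on $\mathcal G$, and the claim follows.

Extend $h|_{\mathcal G}$ to a $C$-Lipschitz function $g_0$ with $|g_0|\le4\delta R$. By (14), (16) and the measure bound, $\int_{B'_{R/4}}|\nabla g_0|^2\le C\mathsf S$. Let $g$ be the mollification of $g_0$ at scale $1$. Then $|D^jg|\le C$ for $1\le j\le k$, and
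$$\int_{B'_{R/5}}\Big(|g-g_0|^2+\sum_{j=1}^k|D^jg|^2\Big)\le C\mathsf S.\tag{17}$$

Let $\bar g$ be the mean of $g$ on $B'_{R/5}$. We may assume the following convergences on $B'_{1/5}$:

* $(g(Rz)-\bar g)/(\epsilon R)\to H$, weakly in $H^1$ and strongly in $L^2$, with $\|H\|_{H^1}\le C$;
* $\epsilon^{-2}\mathsf e_U(Rz)\,dz\rightharpoonup\mu$;
* $\epsilon^{-2}\big(\mathsf e_U+\sum_{j=1}^k|D^jg|^2\big)(Rz)\,dz\rightharpoonup\lambda$.

By (17), the first limit is unchanged if $g(Rz)$ is replaced by $g_0(Rz)$. The set $\mathcal G\cap\{\mathsf e_U\le\epsilon\}$ fills a fraction $1-o(1)$ of $B'_{R/5}$, and $\nabla g_0=\nabla h$ almost everywhere on it. So (16) and weak lower semicontinuity give
$$\mu\ge\frac\sigma2|\nabla H|^2\,dz.\tag{18}$$

**Step 3: comparison with graphs.** For a function $f(y)$, put $Q_f(y,t)=q(t-f(y))$. If the derivatives of $f$ of orders $1,\dots,k$ are bounded by $C$, the chain rule and (13) give
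$$\mathsf e_{Q_f}\le C\sum_{j=1}^k|D^jf|^2.\tag{19}$$
If $f(y)=\bar g+\epsilon R\,\Psi(y/R)$ with $\Psi$ smooth and fixed, then $D^jf=O(\epsilon/R)$ for $j\ge2$. In this case (3) gives
$$\epsilon^{-2}\mathsf e_{Q_f}(Rz)\to\frac\sigma2|\nabla\Psi(z)|^2\quad\text{locally uniformly}.\tag{20}$$

We also have
$$\|U-Q_g\|^2_{H^k(B'_{R/5}\times\mathbb R)}\le C\delta R\,\mathsf S=o(R\,\mathsf S).\tag{21}$$
To see this, consider the slice integral of $|U-Q_g|^2+|\partial_t^k(U-Q_g)|^2$. On $\mathcal G$ it is at most $C(\mathsf e_U+|g-g_0|^2)$, by Lemma 2. Off $\mathcal G$ it is at most $C(\delta R+\mathsf e_U)$. The other derivatives of order $k$ are controlled by $\mathsf e_U+\mathsf e_{Q_g}$, by (13). Integrating in $y$ and interpolating gives (21).

**Step 4: gluing.** Fix $0<r<s<1/5$ and a smooth $\Psi$. Let $f$ be as in (20), and put $V=B'_s\setminus B'_r$. We construct a function $Z$ over $RV$ that agrees with $Q_f$ near one of the spheres $|y|=rR$, $|y|=sR$, and with $U$ near the other. Either order is allowed. It will satisfy
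$$\limsup\frac1{\mathsf S}\int_{RV}\mathsf e_Z\le\operatorname{Err}(\Psi):=C\lambda(\overline V)+C\int_V|\nabla\Psi|^2+\frac C{(s-r)^2}\int_V|H-\Psi|^2,\tag{22}$$
with $C$ independent of $r,s,\Psi$.

Split $RV$ into two annuli of equal width. In the one adjacent to $Q_f$, take $Z=Q_{\tilde f}$, where $\tilde f=f+\eta(y/R)(g-f)$ and $\eta$ is a cutoff passing from $0$ to $1$. Since $g-f=o(R)$, the derivatives of $\tilde f$ are eventually bounded independently of $r,s,\Psi$. So (19) bounds this part by $\operatorname{Err}(\Psi)$. In this computation, the terms of $D^j\tilde f$ with $j\ge2$ that contain derivatives of $\eta$ contribute only $o(\mathsf S)$.

In the other annulus, pass from $Q_g$ to $U$ by a cutoff across a shell of unit width. For uniformly bounded $\varphi$ we have $J(q+\varphi)-\sigma\le C\|\varphi\|^2_{H^k}$. So on this shell, (13) gives
$$\mathsf e_Z\le C\mathsf e_{Q_g}+C\sum_{j=0}^k\int|D^j(U-Q_g)|^2\,dt .$$
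There are about $(s-r)R/2$ disjoint shells. By (21), on one of them the last term integrates to $o(\mathsf S)$. This proves (22).

**Step 5: $H$ is harmonic.** Use Step 4 with $Q_f$ inside and $U$ outside. All heights involved are $o(R)$, so (15) applies. With (20) it gives
$$\mu(B_r')\le\frac\sigma2\int_{B_r'}|\nabla\Psi|^2+\operatorname{Err}(\Psi).$$
By density, this holds for every $\Psi\in H^1(B'_{1/5})$.

Take $r$ with $\lambda(\partial B_r')=0$, take $\Psi\in H+H_0^1(B_r')$, and let $s\downarrow r$. The error term tends to zero. Comparing with (18), we see that $H$ minimizes the Dirichlet integral. So $H$ is harmonic in $B'_{1/5}$, and for these radii
$$\mu(\overline{B_r'})=\frac\sigma2\int_{B_r'}|\nabla H|^2.\tag{23}$$

**Step 6: tilting.** Put $p=\nabla H(0)$ and $\ell(z)=H(0)+p\cdot z$. By harmonicity, $|p|+\sup_{B'_{1/10}}|D^2H|\le C$. Cutting off $H-\ell$ gives a smooth $\Psi$ that equals $H$ on $B'_{3\theta}$, equals $\ell$ outside $B'_{4\theta}$, and satisfies
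$$\int_{B'_{4\theta}}\big(|\nabla\Psi|^2-|p|^2\big)=\int|\nabla(\Psi-\ell)|^2\le C\theta^{d+2}.\tag{24}$$
Choose $2\theta<r<s<3\theta$ such that (23) holds and $\operatorname{Err}(\Psi)\le\theta^{d+2}$.

Now use Step 4 in the opposite order, with $U$ inside and $Q_f$ outside. This defines $Z$ on all of $\mathbb R^n$. For $|y|\ge4\theta R$, it equals the planar function
$$\Pi(x)=q\big(t-\bar g-\epsilon R\,\ell(y/R)\big)=q(\gamma\,x\cdot\nu'-\text{const}),$$
where
$$\gamma=\sqrt{1+\epsilon^2|p|^2},\qquad\nu'=(-\epsilon p,1)/\gamma .$$
In particular $|\nu'-e_n|\le C_0\epsilon$. Integrating along vertical lines and using (20) and (22)–(24), we get
$$\int_{\mathbb R^n}\big(e(Z)-e(\Pi)\big)=\int_{B'_{4\theta R}}(\mathsf e_Z-\mathsf e_\Pi)\le\big(C\theta^{d+2}+o(1)\big)\mathsf S .$$

We now compute the same integral along lines parallel to $\nu'$. Let $T_l$ be the infinite cylinder of radius $l$ about $\mathbb R\nu'$. Outside $T_R$, the integrand vanishes unless $|t|\ge R/2$, so its contribution is exponentially small. Since $q$ is stationary under dilations,
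$$E(\Pi;T_R)=\omega_dR^dJ(q(\gamma\,\cdot))=\omega_dR^d\big(\sigma+O(\epsilon^4)\big).$$
The restriction of $Z$ to any line parallel to $\nu'$ belongs to $X$, so it has energy at least $\sigma$. Subtracting this lower bound for the lines in $T_R\setminus T_{\theta R}$ gives
$$E(Z;T_{\theta R})\le\sigma\omega_d(\theta R)^d+\big(C\theta^{d+2}+o(1)\big)\mathsf S .$$
On $\mathcal C(\theta R,\nu')\subset B_{2\theta R}$ we have $Z=U$, and the energies of $U$ and $u$ there differ by $o(\mathsf S)$. Hence $\mathcal E(\theta R,\nu')\le C_1\theta^2\epsilon^2$ eventually. ∎

## 6. Proofs of the symmetry theorems

**Proposition 9.** *Let $R_i\to\infty$. Let $u_i$ be flat at $(R_i,\nu)$, with $\mathcal E(R_i,\nu)\le\epsilon^2$ for a fixed $\epsilon\in(0,\epsilon_0]$. If $u_i\to u$ in $C^\infty_{\rm loc}$, then $u=q(x\cdot\nu_*-h)$ with $|\nu_*-\nu|\le C\epsilon$.*

*Proof.* Iterate Proposition 8 with $r_j=\theta^jR_i$ and $\epsilon_j^2=\max\{\theta^j\epsilon^2,r_j^{-n}\}$. Given a large $L$, stop when $r_j\in[L,L/\theta)$. The direction has then changed by at most $C(\epsilon+L^{-n/2})$. For large $i$, the final value is $\epsilon_j^2=r_j^{-n}$.

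Let $i\to\infty$ along a subsequence. We obtain a radius $r_L\ge L$ and a direction $\nu_L$ such that $|u(\pm r_L\nu_L)-a^\pm|\le\rho$ and
$$E(u;\mathcal C(r_L,\nu_L))\le\sigma\omega_dr_L^d+r_L^{-1}.\tag{25}$$
Inequality (12) also passes to the limit. Subtracting it from (25) gives
$$\int_{\mathcal C(r_L,\nu_L)}\big(|D^ku|^2-|\partial_{\nu_L}^ku|^2\big)\le C/L .$$

Let $L\to\infty$ along a sequence for which $\nu_L\to\nu_*$. Then $D^{k-1}\partial_\xi u=0$ for every $\xi\perp\nu_*$. So $\partial_\xi u$ is a bounded polynomial, hence a constant. The constant is zero because $u$ is bounded.

Thus $u=v(x\cdot\nu_*)$. Dividing (25) by $r_L^d$ and passing to the limit gives $J(v)\le\sigma$. Hence $v$ tends to wells at $\pm\infty$, and the values $u(\pm r_L\nu_L)$ identify these wells as $a^\pm$. So $v\in X$, and (H) shows that $v$ is a translate of $q$. ∎

### Proof of Theorem B

Since $u$ is nonconstant, Lemma 6(2) shows that $\Gamma(u)\neq\emptyset$. Translate so that $0\in\Gamma(u)$; this does not change the blow-down limits.

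By Lemma 7, $u(R_i\cdot)\to u_F$ along some sequence $R_i\to\infty$, where $F$ minimizes perimeter in $\mathbb R^n$ and $0\in\partial F$. If $n\le7$, then $F$ is a half-space. Whenever $F=\{x\cdot\nu>0\}$, Lemma 7 shows that $u$ is eventually flat at $(R_i,\nu)$ and that $\mathcal E(R_i,\nu)\to0$. Proposition 9, with $u_i=u$, gives the conclusion.

It remains to prove boundedness in the model cases when $n<4k$. Let $0\le\eta\le1$ be a cutoff on any unit ball, and put $Y_j=\|\eta^{k+j}D^ju\|_2$. Integration by parts gives $Y_j^2\le CY_{j-1}(Y_j+Y_{j+1})$ for $1\le j<k$. Hence $Y_j\le\delta Y_k+C_\delta Y_0$ for $j<k$ and every $\delta>0$. Testing the equation with $\eta^{4k}u$ then yields
$$Y_k^2+\int\eta^{4k}u^4\le CY_0^2\le C\Big(\int\eta^{4k}u^4\Big)^{1/2}.$$
So $u$ is uniformly locally bounded in $L^4$. Elliptic estimates for $Au=u-u^3$ improve a local $L^p$ bound to a local $L^{p'}$ bound whenever $1/p'>3/p-2k/n$. Since $4>n/k$, finitely many steps give a uniform $L^\infty$ bound. ∎

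### Proof of Theorem C

The first assertion is Lemma 7 with $R_i=1/\varepsilon_i$.

Put $u_i(x)=v_i(x_i+\varepsilon_ix)$, and choose $\rho$ so small that $0\in\Gamma(u_i)$. Fix $\epsilon\in(0,\epsilon_0]$. Since $\partial F$ is smooth near $x_0$, Lemma 7 shows that for small $r$ and large $i$, the function $u_i$ is flat at $(r/\varepsilon_i,\nu)$ with excess at most $\epsilon^2$. By Proposition 9, every limit of $u_i$ is a planar copy of $q$, with direction within $C\epsilon$ of $\nu$. Since $\epsilon$ is arbitrary, the direction is $\nu$.

In the model cases, $q$ has the single zero $0$, and $q'(0)>0$. So if zeros $x_i$ of $v_i$ converge to a regular point $x$, then $\varepsilon_i\nabla v_i(x_i)\to q'(0)\nu(x)$. Consequently, in a small cylinder about $x_0$ and for large $i$, we have $\partial_\nu v_i>0$ at every zero. Also, $v_i$ has opposite signs on the top and bottom of the cylinder. The zero set is therefore a graph, and both the graphs and their normals converge uniformly. ∎

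### Proof of Corollary D

We first show that $u$ is a minimizer, by convex duality and the sliding method. Note that $|u|<1$.

Since $\beta\ge\sqrt8$, we can write $A+2=(-\Delta+\lambda_1)(-\Delta+\lambda_2)$ with $\lambda_1,\lambda_2>0$. So the kernel $G$ of $(A+2)^{-1}$ on $\mathbb R^n$ is positive, with integral $\frac12$.

Let $\Theta(s)=s^2-W(s)$ for $|s|\le1$, and $\Theta(s)=2|s|-1$ otherwise. This function is convex and $C^1$, and $\Theta(s)\ge s^2-W(s)$ on $\mathbb R$. Its convex conjugate $\Theta^*$ is continuous on $[-2,2]$. With $v=\Theta'(u)$, the equation reads $u=G*v$.

Let $\varphi\in C_c^\infty(B)$ for a ball $B$, and put $\phi=\Theta'(u+\varphi)-v$. Fenchel's equality gives
$$E(u+\varphi;B)-E(u;B)\ge\frac12\langle(A+2)\varphi,\varphi\rangle-\int\phi\varphi+\int\big[\Theta^*(v+\phi)-\Theta^*(v)-u\phi\big].$$
Completing the square, the right side is at least
$$I(\phi):=\int\big[\Theta^*(v+\phi)-\Theta^*(v)-u\phi\big]-\frac12\int\phi\,(G*\phi).$$

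Minimize $I$ over all $\phi$ that vanish outside $B$ and satisfy $|v+\phi|\le2$. A minimizer exists, because the first term is convex and the second is weakly continuous. It satisfies $v+\phi=\Theta'(z)$ in $B$, where $z=G*(v+\phi)$ is continuous and $|z|<1$.

Let $s\ge0$ be the least number such that $u(\cdot+se_n)\ge z$ on $\overline B$. It exists by monotonicity and the limit assumption. Then $v(\cdot+se_n)\ge v+\phi$ almost everywhere in $\mathbb R^n$. If $s>0$, this inequality is strict outside $B$. Convolving with $G$ then gives $u(\cdot+se_n)>z$ everywhere, which contradicts the minimality of $s$.

So $z\le u$ on $B$, and symmetrically $z\ge u$. The minimizer is therefore $\phi=0$. Hence $I\ge0$, and $u$ is a minimizer.

For $n\le7$, Theorem B now applies. For $n=8$, a blow-down $F$ of $u$ is a nontrivial perimeter minimizer with $\partial_81_F\ge0$. Such a set is a half-space by De Giorgi's classical argument, which we recall. A tangent cone to $F$ at infinity is smooth away from $0$. On its connected link, the normal component $\nu_8\ge0$ solves $\Delta\nu_8+|\mathrm{II}|^2\nu_8=0$. If $\nu_8>0$, integrating shows that the cone is flat. Otherwise $\nu_8\equiv0$, so the cone is invariant along $e_8$; it then has no singular point and is again flat. Thus $F$ is a half-space, and Theorem B applies. ∎
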